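\documentclass[11pt,a4paper,reqno]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbf H}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\DeclareMathOperator*{\Lim}{Lim}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

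\begin{document}

\title{Stiffness for automorphism groups of subshifts\\ and other expansive systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For an expansive homeomorphism $T$ of a compact metric space $X$, for instance a subshift, let $\Aut(X,T)$ be the group of homeomorphisms that commute with $T$. We prove that the action of this group is stiff in the sense of Furstenberg: for every symmetric random walk on $\Aut(X,T)$ with finite first moment, every stationary probability measure on $X$ is invariant. Nothing else is assumed about the system or about the group generated by the walk, and the measure need not be $T$-invariant. It follows that each orbit closure of each group of one-dimensional reversible cellular automata carries an invariant measure, even if the local rules vary from site to site. We also determine the stationary measures for the automorphism group of a mixing shift of finite type, and we obtain stiffness of symmetric walks on arbitrary finitely generated groups of affine maps of tori and solenoids in any characteristic. Examples show that symmetry cannot be dropped and that no moment of order less than one suffices.
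\end{abstract}

{\let\thefootnote\relax\footnotetext{\emph{MSC 2020:} 37B10, 37B15, 37A35, 60B15}}

\tableofcontents

\section{Introduction}\label{sec:intro}

\subsection{The automorphism group of an expansive system}

Let $T$ be a homeomorphism of a compact metric space $(X,d)$. For a finite interval $J\subset\Z$ put
\[
d_J(x,y):=\max_{i\in J}d(T^ix,T^iy).
\]
Throughout, $T$ is \emph{expansive}: there is $c>0$ such that $\sup_{i\in\Z}d(T^ix,T^iy)\le 2c$ forces $x=y$. By compactness,
\begin{equation}\label{eq:uniform}
\forall\eta>0\ \exists k\in\N:\qquad d_{[-k,k]}(x,y)\le 2c\ \Longrightarrow\ d(x,y)\le\eta .
\end{equation}
The main examples are the subshifts $X\subseteq A^\Z$ over a finite alphabet $A$, with the shift $T=\sigma$.

The homeomorphisms of $X$ that commute with $T$ form a countable group $\Aut(X,T)$. The \emph{radius} $r(g)$ of $g\in\Aut(X,T)$ is the least integer $r\ge0$ such that
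\[
d_{[-r,r]}(x,y)\le c\ \Longrightarrow\ d(gx,gy)\le c\ \text{ and }\ d(g^{-1}x,g^{-1}y)\le c .
\]
It is finite by \eqref{eq:uniform}, and
\[
r(g^{-1})=r(g),\qquad r(gh)\le r(g)+r(h).
\]
The automorphisms of a subshift are its reversible cellular automata \cite{Hedlund}, and $r(g)$ is, up to a bounded error, the larger of the usual radii of $g$ and $g^{-1}$. Already for the full shift, $\Aut(X,\sigma)$ contains non-abelian free groups \cite{BLR}. So there is no general fixed point theorem that provides invariant measures.

\subsection{Stationary measures and stiffness}\label{subsec:stiffness}

\begin{definition}
Let a countable group $\Gamma$ act by homeomorphisms on a compact metric space $Y$, and let $\mu$ be a probability on $\Gamma$. A Borel probability $\nu$ on $Y$ is \emph{$\mu$-stationary} if $\nu=\sum_g\mu(g)\,g\nu$, and it is \emph{$\mu$-invariant} if $g\nu=\nu$ for all $g\in\supp\mu$. The action is \emph{$\mu$-stiff} if each $\mu$-stationary measure is $\mu$-invariant. We call $\mu$ \emph{symmetric} if $\mu(g^{-1})=\mu(g)$ for all $g$.
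\end{definition}

Every non-empty closed $\Gamma$-invariant set carries a stationary measure. The problem of deciding which natural actions are stiff goes back to Furstenberg \cite{F98}. For groups that commute with an expansive map it has been approached from two sides.
\begin{enumerate}[a)]
\item Furstenberg's example is $\SL_d(\Z)$ acting on $\T^d$, which commutes with the expanding map $x\mapsto 2x$. Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and Benoist and Quint \cite{BQ1,BQ2} classified the stationary measures for subgroups that satisfy irreducibility or semisimplicity conditions. Eskin and Lindenstrauss \cite{EL} replaced these by an expansion condition, and Bader and Vigdorovich \cite{BV} treated arithmetic groups with special step distributions. Recently Frisch and Vigdorovich \cite{FV} proved stiffness of $\SL_d(\Z)$ for all non-degenerate $\mu$, using an equidistribution criterion that extends to solenoids in any characteristic, to nilmanifolds and to smaller groups. All these arguments use the algebraic structure of the action.\footnote{Stiffness theorems for non-linear actions, such as \cite{BRH,CD}, use the derivative cocycle instead.}

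\item For general subshifts the literature is concerned with a much weaker property. Frisch and Tamuz \cite[Question~1.3]{FT} asked whether there always is at least one $\Aut(X,\sigma)$-invariant probability, and they proved this for zero entropy. Further classes of subshifts were treated in \cite{CK,CCKP}. For mixing shifts of finite type, the measures invariant under the whole automorphism group were determined in \cite{BLR}. All these measures are shift-invariant. We know of no earlier work that formulates or studies stiffness for groups of non-linear cellular automata.
\end{enumerate}
We solve the stiffness problem for symmetric random walks in both settings at once, see Theorem~\ref{theo:main}:
\begin{equation}\label{eq:summary}
\text{\parbox{0.85\textwidth}{If $T$ is expansive and $\mu$ is a symmetric probability on $\Aut(X,T)$ with $\sum_g\mu(g)\,r(g)<\infty$, then every $\mu$-stationary probability on $X$ is $\mu$-invariant.}}
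\end{equation}
In particular, every non-empty closed set $Z\subseteq X$ that is invariant under a subgroup of $\Aut(X,T)$ carries a measure invariant under that subgroup. The question in b) is the case $Z=X$. That case involves only $T$-invariant measures, for which \eqref{eq:summary} is comparatively easy (Proposition~\ref{prop:T-invariant}). The substance of \eqref{eq:summary} lies in the measures that are not $T$-invariant, such as those on a typical closed set $Z$ that is not $T$-invariant.

Unlike most results in a), statement \eqref{eq:summary} needs symmetry, and it does not classify the invariant measures. On the other hand, it puts no condition on the group.

\subsection{Entropy of windows as an obstruction}

Consider a subshift with a stationary measure that is not invariant. Then the present configuration remembers the steps of the walk: a window $[-b,b]$ with $b\ge Cn$ holds an amount $\delta n$ of information about the last $n$ steps. This is a localized form of the positivity of Furstenberg entropy \cite{F63,KV}. Equivalently, once the steps are fixed, each large window loses entropy $\delta n$ in $n$ steps. Counting does not exclude this, because the ends of a window can transmit an amount of order $n$ in that time.\footnote{Holley and Stroock \cite{HS} compare entropy production with a boundary term to show that stationary measures of stochastic Ising models in low dimension are Gibbs. There the sites are updated independently. Here the same random map is applied at all sites.}

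We look at three times $-n,0,n$ on a two-sided random path. Far from the origin, the stationary measure resembles on average a $T$-invariant one, which is known to be invariant. For the latter, subadditivity shows that the windows of radius $b-u$ at time $-n$ and of radius $b+u$ at time $n$ determine the window of radius $b$ at time $0$, up to entropy $o(n)$. Using this for many values of $u$ at once, we find that the entropy at time $0$ is, on average over $b$, essentially at most the mean of the entropies at the times $\pm n$. By symmetry, both time directions are typical for the walk. So entropy cannot be lost at a linear rate.

\subsection{Outline}

Section~\ref{sec:general} contains the general theory and the main result, Theorem~\ref{theo:main}. In Section~\ref{sec:special} we apply it to local rules that vary from site to site, to shifts of finite type, and to tori and solenoids. Section~\ref{sec:examples} shows that the hypotheses are needed. The proofs of two lemmas are postponed to Section~\ref{sec:proofs}.

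\section{Stationary measures on expansive systems}\label{sec:general}

In this section and in Section~\ref{sec:proofs}, $\mu$ is a probability on $\Aut(X,T)$ with
\[
\bar r:=\sum_g\mu(g)\,r(g)<\infty .
\]
Let $g_1,g_2,\dots,g_1',g_2',\dots$ be independent with law $\mu$, and put $w_n=g_n\cdots g_1$ and $w_n'=g_n'\cdots g_1'$. Then $\E\,r(w_n)\le n\bar r$. In entropy expressions, $x$ is a random point of $X$ that is independent of all these steps.

We write $H$ and $I$ for Shannon entropy and mutual information, and $\HH$ for \emph{entropy conditioned on all steps}. Thus $\HH$ is obtained by computing the entropy for fixed steps and then averaging over the steps, and it obeys the usual rules.

We also fix a Banach limit $\Lim_b$, that is, a positive, normalized, translation invariant linear functional on bounded sequences. It applies to sequences that are defined only for large $b$.

\subsection{Covering numbers and windows}\label{subsec:windows}

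For each finite interval $J$ we construct a finite Borel partition $\xi_J$ of $X$. If $J=[0,L)$, choose a maximal set $\{z_1,\dots,z_m\}$ with mutual $d_J$-distances greater than $c/4$, and a number $\rho\in(c/4,c/2)$. The open $d_J$-balls $B(z_j,\rho)$ cover $X$. The cells of $\xi_J$ are the non-empty sets $B(z_j,\rho)\setminus\bigcup_{i<j}B(z_i,\rho)$, and we call $z_j$ the \emph{centre} of this cell. For the other intervals put $\xi_{J+i}:=T^{-i}\xi_J$, and translate the centres as well. Each cell of $\xi_J$ has $d_J$-diameter at most $c$.

If a $T$-invariant probability $\lambda$ is given, the numbers $\rho$ can be chosen so that all cells have $\lambda$-null boundary. Then we call the partitions \emph{adapted to $\lambda$}.

Write $[x]_J$ for the index of the cell of $\xi_J$ that contains $x$, so that $[x]_{J+i}=[T^ix]_J$, and abbreviate $[x]_b:=[x]_{[-b,b]}$.\footnote{For a subshift one may take $[x]_J=(x_i)_{i\in J}$ instead. Then Lemma~\ref{lem:cover} is not needed, and \eqref{eq:basic} holds with the usual radius.} Let $J^{-r}$ be the interval $J$ with $r$ points removed at each end; it may be empty. The next lemma is a version of the standard covering estimate for expansive maps, compare \cite{Bowen}.

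\begin{lemma}\label{lem:cover}
There is $\kappa>0$, independent of the choices made above, with the following property. If $g\in\Aut(X,T)$ and $E\subseteq X$ has $d_J$-diameter at most $c$, then for each interval $J'$ the set $gE$ meets at most $\exp\bigl(\kappa(1+\#(J'\setminus J^{-r(g)}))\bigr)$ cells of $\xi_{J'}$.
\end{lemma}

\begin{proof}
Take $k$ from \eqref{eq:uniform} for $\eta=c/4$, and a partition $\alpha$ of $X$ into $N$ sets of diameter at most $c/4$. Let $J''=J'\cap J^{-r(g)}$. The set $gE$ has $d_{J''}$-diameter at most $c$. So the centres $z,z'$ of two cells of $\xi_{J'}$ that meet $gE$ satisfy $d_{J''}(z,z')\le2c$, and hence $d(T^iz,T^iz')\le c/4$ for all $i\in(J'')^{-k}$. If $z\ne z'$, there is therefore some $i\in J'\setminus(J'')^{-k}$ for which $T^iz$ and $T^iz'$ lie in different members of $\alpha$. The number of such centres is thus at most $N^{\#(J'\setminus J^{-r(g)})+2k}$. Take $\kappa=(2k+1)\log(N+1)$.
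\end{proof}

Consequently, whatever the law of $x$, if the interval $J$ is the union of intervals $J_1,\dots,J_m$, then
\begin{equation}\label{eq:basic}
H\bigl([gx]_{J'}\,\big|\,[x]_{J_1},\dots,[x]_{J_m}\bigr)\le\kappa\bigl(1+\#(J'\setminus J^{-r(g)})\bigr).
\end{equation}
For symmetric windows with $b,b'\ge0$ this gives
\begin{equation}\label{eq:symmetric}
\max\bigl\{H([gx]_{b'}\mid[x]_b),\ H([x]_{b'}\mid[gx]_b)\bigr\}\le\kappa\bigl(1+2(b'-b+r(g))^+\bigr).
\end{equation}

\subsection{The information stored in a window}

In this subsection $\mu$ need not be symmetric.

\begin{lemma}\label{lem:memory}
Let $\nu$ be $\mu$-stationary but not $\mu$-invariant, and let $x$ have law $\nu$. There are $\delta>0$ and $C\in\N$ such that
\[
H([x]_b)-\HH([w_nx]_b)\ge\delta n\qquad\text{for all }n\ge1\text{ and }b\ge Cn .
\]
\end{lemma}

\begin{proof}
Choose $g\in\supp\mu$ with $g\nu\neq\nu$, and a Borel set $U$ with $\nu(\partial U)=0$ and $g\nu(U)\ne\nu(U)$. Put $u_j=1_U(w_jx)$. All points $w_jx$ have law $\nu$. In particular $u_1$ is not independent of $g_1$, so
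\[
2\delta:=I(g_1;u_1)>0 .
\]
Let $y=[w_nx]_b$ and $\omega_j=(g_{j+1},\dots,g_n)$. The pair $(g_j,u_j)$ has the law of $(g_1,u_1)$ and is independent of $\omega_j$. By the chain rule,
\begin{align*}
H([x]_b)-\HH([w_nx]_b)&=I(y;g_1,\dots,g_n)=\sum_{j=1}^nI(g_j;y\mid\omega_j)\\
&\ge\sum_{j=1}^n\bigl(I(g_j;u_j\mid\omega_j)-H(u_j\mid y,\omega_j)\bigr)
=2\delta n-\sum_{j=1}^nH(u_j\mid y,\omega_j).
\end{align*}
It remains to choose $C$ so that $H(u_j\mid y,\omega_j)\le\delta$.

Let $\eta>0$, take $k$ from \eqref{eq:uniform}, and let $C>k$. Put $h=g_n\cdots g_{j+1}$. The point $w_jx$ lies in the image under $h^{-1}$ of the cell with index $y$. This set is determined by $(y,\omega_j)$, and it has diameter at most $\eta$ if $r(h)\le b-k$. Select a point $z=z(y,\omega_j)$ in it. If $1_U(z)\ne u_j$, then either $r(h)>b-k$, or $w_jx$ belongs to the set $U_\eta$ of points within distance $\eta$ of both $U$ and $X\setminus U$. As $b-k\ge(C-k)n$, Markov's inequality gives
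\[
\PP\bigl(1_U(z)\ne u_j\bigr)\le\nu(U_\eta)+\frac{\bar r}{C-k}.
\]
Since $\nu(U_\eta)\to\nu(\partial U)=0$ as $\eta\to0$, this bound becomes arbitrarily small if we choose first $\eta$ and then $C$. Fano's inequality finishes the proof.
\end{proof}

\begin{proposition}\label{prop:T-invariant}
If $\lambda$ is $\mu$-stationary and $T$-invariant, then it is $\mu$-invariant.
\end{proposition}

\begin{proof}
For a $T$-invariant probability $\tau$ let $a_L(\tau)$ be the entropy of $\xi_{[0,L)}$. By \eqref{eq:basic} the sequence $a_L(\tau)+\kappa$ is subadditive. Hence $h(\tau):=\lim_La_L(\tau)/L$ exists, and $a_L(\tau)\ge Lh(\tau)-\kappa$ for all $L$. Also by \eqref{eq:basic}, $|a_L(g\tau)-a_L(\tau)|\le\kappa(1+2r(g))$, so $h(g\tau)=h(\tau)$. Therefore
\[
a_L(g\lambda)\ge Lh(\lambda)-\kappa\qquad\text{for all $L$ and all }g\in\Aut(X,T).
\]
If $\lambda$ were not $\mu$-invariant, Lemma~\ref{lem:memory} would give, with $L=2Cn+1$,
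\[
\delta n\le a_L(\lambda)-\E\,a_L(w_n\lambda)\le a_L(\lambda)-Lh(\lambda)+\kappa=o(n),
\]
which is absurd.
\end{proof}

For any probability $\nu$ on $X$ put $\nu_b=\frac12(T^b\nu+T^{-b}\nu)$, and define a probability $\bar\nu$ by
\[
\int f\,d\bar\nu=\Lim_b\int f\,d\nu_b\qquad(f\in C(X)).
\]

\begin{corollary}\label{cor:average}
If $\nu$ is $\mu$-stationary, then $\bar\nu$ is $T$-invariant and $\mu$-invariant.
\end{corollary}

\begin{proof}
The translation invariance of $\Lim$ gives $T\bar\nu=\bar\nu$. The operator $f\mapsto\sum_g\mu(g)f\circ g$ preserves $C(X)$ and commutes with $T$. So all $\nu_b$ are stationary, and hence so is $\bar\nu$. Now apply Proposition~\ref{prop:T-invariant}.
\end{proof}

\subsection{Three windows on a random path}

For a probability $\tau$ on $X$ and integers $n\ge1$, $u$ and $b\ge|u|$ define
\[
e_\tau(n,u,b):=\HH\bigl([x]_b\,\big|\,[w_nx]_{b+u},\,[w_n'x]_{b-u}\bigr),\qquad\text{where $x$ has law $\tau$.}
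\]
By \eqref{eq:symmetric} this is bounded in $b$, so we may put $e_\tau(n,u):=\Lim_be_\tau(n,u,b)$.

The next proposition is the only place where symmetry enters. The function $\Phi$ in its proof measures the information that crosses a moving boundary. It is a relative of Milnor's directional entropy \cite{Milnor}.

\begin{proposition}\label{prop:midpoint}
Let $\mu$ be symmetric and $\lambda$ be $\mu$-invariant. Then, for all integers $q\ge1$ and $k$,
\[
\lim_{t\to\infty}\tfrac1t\,e_\lambda(qt,kt)=0 .
\]
\end{proposition}

\begin{proof}
Let $x$ have law $\lambda$, and put
\[
D(n,u,b):=\HH\bigl([w_nx]_{b+u}\mid[x]_b\bigr),\qquad\Phi(n,u):=\Lim_bD(n,u,b).
\]
This makes sense because $0\le D(n,u,b)\le\kappa(1+2|u|+2n\bar r)$. Given $n,m\ge1$, integers $u,v$ and a large $b$, consider
\[
A=[w_nx]_{b+u},\qquad B=[w_m'x]_{b-v},\qquad C=[x]_b .
\]
As $\lambda$ is $\mu$-invariant, the point $x'=w_m'x$ has law $\lambda$ and is independent of the steps. As $\mu$ is symmetric, $(w_m')^{-1}$ has the law of $w_m$, and $w_n(w_m')^{-1}$ has the law of $w_{n+m}$. Expressing $A$, $B$ and $C$ through $x'$ we find
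\[
\HH(C\mid B)=D(m,v,b-v),\qquad\HH(A\mid B)=D(n+m,u+v,b-v),
\]
while $\HH(A\mid C)=D(n,u,b)$. By the chain rule,
\[
\HH(A\mid B)+\HH(C\mid A,B)=\HH(A,C\mid B)\le\HH(C\mid B)+\HH(A\mid C).
\]
Hence
\begin{equation}\label{eq:subadditive}
\Phi(n+m,u+v)+\Lim_b\HH(C\mid A,B)\le\Phi(n,u)+\Phi(m,v).
\end{equation}
In particular, $\phi(t):=\Phi(qt,kt)$ is non-negative and subadditive, so $\phi(t)/t$ has a finite limit. With $n=m=qt$ and $u=v=kt$, inequality \eqref{eq:subadditive} gives $e_\lambda(qt,kt)\le2\phi(t)-\phi(2t)=o(t)$.
\end{proof}

The following two lemmas are proved in Section~\ref{sec:proofs}. The first one carries Proposition~\ref{prop:midpoint} from $\bar\nu$ back to $\nu$. The second one turns it into a convexity inequality.

\begin{lemma}\label{lem:transfer}
Let $\nu$ be $\mu$-stationary, and let the partitions be adapted to $\bar\nu$. Then
\[
e_\nu(n,u)\le2\,e_{\bar\nu}(n,u)+7\kappa\qquad\text{for all $n\ge1$ and }u\in\Z .
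\]
\end{lemma}

\begin{lemma}\label{lem:convexity}
Let $x$ have an arbitrary law $\nu$. For all integers $n,t,K\ge1$,
\[
2\Lim_b\bigl(H([x]_b)-\HH([w_nx]_b)\bigr)\le3\kappa t+\sum_{|k|\le K}e_\nu(n,kt)+4\kappa\,\E\bigl(r(w_n)-Kt\bigr)^++4\kappa(K+1).
\]
\end{lemma}

\subsection{Stiffness}

\begin{theorem}\label{theo:main}
Let $T$ be an expansive homeomorphism of a compact metric space $X$, and let $\mu$ be a symmetric probability on $\Aut(X,T)$ with $\sum_g\mu(g)\,r(g)<\infty$. Then every $\mu$-stationary Borel probability on $X$ is invariant under the group generated by $\supp\mu$.
\end{theorem}

\begin{proof}
Suppose that $\nu$ is $\mu$-stationary but not $\mu$-invariant. By Corollary~\ref{cor:average}, $\bar\nu$ is $T$-invariant and $\mu$-invariant. Choose partitions adapted to $\bar\nu$, and take $\delta$ from Lemma~\ref{lem:memory}. Fix integers $q,K\ge1$ with
\[
2\delta q>3\kappa\qquad\text{and}\qquad K\ge q\bar r .
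\]
Lemmas~\ref{lem:memory}, \ref{lem:transfer} and~\ref{lem:convexity}, applied with $n=qt$, yield for every $t\ge1$
\[
2\delta qt\le3\kappa t+\sum_{|k|\le K}\bigl(2\,e_{\bar\nu}(qt,kt)+7\kappa\bigr)+4\kappa\,\E\bigl(r(w_{qt})-Kt\bigr)^++4\kappa(K+1).
\]
As $t\to\infty$, the sum is $o(t)$ by Proposition~\ref{prop:midpoint}. By the law of large numbers in $L^1$,
\[
\E\bigl(r(w_{qt})-Kt\bigr)^+\le\E\,\Bigl|\sum_{j=1}^{qt}r(g_j)-qt\,\bar r\Bigr|=o(t).
\]
So $2\delta q\le3\kappa$, contrary to the choice of $q$.
\end{proof}

Stiffness passes to closed invariant subsets and, by a standard lifting argument (see e.g.\ \cite[Sec.~2.3]{BV}), to their factors.

\begin{corollary}\label{cor:factors}
Let a countable group $\Gamma$ act on $X$ by automorphisms of $(X,T)$. Let $Z\subseteq X$ be non-empty, closed and $\Gamma$-invariant, and let $\pi:Z\to Y$ be a continuous equivariant map onto a compact metric $\Gamma$-space.
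\begin{enumerate}[a)]
\item The action on $Y$ is $\mu$-stiff for each symmetric probability $\mu$ on $\Gamma$ with $\sum_g\mu(g)\,r(g)<\infty$.
\item $Z$ and $Y$ carry $\Gamma$-invariant probabilities.
\end{enumerate}
\end{corollary}

\begin{proof}
a) The probabilities on $Z$ that project to a given stationary measure on $Y$ form a non-empty compact convex set, which is preserved by $\nu\mapsto\sum_g\mu(g)\,g\nu$. By the Markov--Kakutani theorem it contains a stationary measure. This measure is $\mu$-invariant by Theorem~\ref{theo:main}, and so is its projection.

b) Choose a symmetric $\mu$ with support $\Gamma$ whose weights decrease so fast that the moment is finite. Apply Theorem~\ref{theo:main} to a stationary measure on $Z$.
\end{proof}

If $\Gamma$ is finitely generated, then $r$ is bounded by a multiple of the word length. So the moment condition holds whenever $\mu$ has \emph{finite first moment} with respect to the word length.

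\section{Specializing to subshifts and to tori}\label{sec:special}

\subsection{Local rules}

Let $Z\subseteq A^\Z$ be any non-empty closed set, shift-invariant or not. Call a homeomorphism $g$ of $Z$ \emph{local} if there is $r$ such that, for each $i$, both $(gz)_i$ and $(g^{-1}z)_i$ are functions of $z_{i-r},\dots,z_{i+r}$. These functions may depend on $i$. The local homeomorphisms of $Z$ form a group.

\begin{corollary}\label{cor:local}
\begin{enumerate}[a)]
\item A finitely generated group $\Gamma$ of local homeomorphisms acts $\mu$-stiffly on $Z$ for each symmetric $\mu$ with finite first moment.
\item There is a probability on $Z$ that is invariant under all local homeomorphisms of $Z$.
\end{enumerate}
\end{corollary}

\begin{proof}
Let $S$ be a finite symmetric generating set of $\Gamma$, and choose one $r$ for all $s\in S$. Let $f_i^s:A^{2r+1}\to A$ be a rule that computes $(sz)_i$. The tuples $f_i=(f_i^s)_{s\in S}$ belong to a finite alphabet $B$, so $f=(f_i)_{i\in\Z}\in B^\Z$. Let $X\subseteq(A\times B)^\Z$ be the closure of $\bigcup_j\sigma^j(Z\times\{f\})$.

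For $s\in S$ consider the block code that keeps the second track and applies, at each site of the first track, the rule for $s$ written at that site. It acts as $s$ on each of the sets $\sigma^j(Z\times\{f\})$. By continuity these codes preserve $X$ and define an action of $\Gamma$ by automorphisms of $(X,\sigma)$. Corollary~\ref{cor:factors}, applied to $Z\times\{f\}$, proves a) and provides a $\Gamma$-invariant probability on $Z$. As this holds for every finitely generated $\Gamma$, b) follows from the compactness of the space of probabilities on $Z$.
\end{proof}

\begin{example}[The boundary of the free group]
The free group $F_2$ acts on the space $\partial F_2$ of infinite reduced words and preserves no probability there. A generator adds or deletes a letter at the front. So the $i$-th letter of the image depends only on the letters at $i\pm1$ and on the first letter. Corollary~\ref{cor:local} shows that no recoding can remove the dependence on the first letter, however redundant the code is: if $F_2$ acts by local homeomorphisms on some $Z$, there is no equivariant Borel map $Z\to\partial F_2$.
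\end{example}

\subsection{Shifts of finite type}

Boyle, Lind and Rudolph \cite[Sec.~10]{BLR} proved that, on an infinite mixing shift of finite type, the only non-atomic Borel probability invariant under the automorphism group is the measure of maximal entropy. This leads to a symbolic analogue of the classification in \cite{BFLM,BQ1}.

\begin{corollary}
Let $X$ be an infinite mixing shift of finite type. Let $\mu$ be a symmetric probability whose support generates $\Aut(X,\sigma)$, with $\sum_g\mu(g)\,r(g)<\infty$. Then each $\mu$-stationary probability is a convex combination of the measure of maximal entropy and of countably many uniform measures on finite $\Aut(X,\sigma)$-orbits.
\end{corollary}

\begin{proof}
The measure is invariant by Theorem~\ref{theo:main}, and so are its atomic and its non-atomic part. The quoted result applies to the latter. The atomic part gives equal mass to the points of an orbit, so it is carried by finite orbits.
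\end{proof}

\subsection{Tori and solenoids}

Let $R_0$ be $\Z$ or $\F_q[t]$, let $0\ne m\in R_0$, and put $R=R_0[1/m]$. Let $Y$ be the compact group dual to $R^d$. For $m=1$ this is $\T^d$ or its analogue over $\F_q((1/t))$. An \emph{affine map} of $Y$ is a map $y\mapsto My+\alpha$, where $\alpha\in Y$ and $M$ is the automorphism dual to a matrix in $\GL_d(R)$.

\begin{corollary}
Every finitely generated group $\Gamma$ of affine maps acts $\mu$-stiffly on $Y$ for each symmetric $\mu$ with finite first moment.
\end{corollary}

\begin{proof}
Let $y\mapsto M_jy+\alpha_j$ $(1\le j\le l)$ be generators. The automorphisms
\[
(y,z_1,\dots,z_l)\mapsto(M_jy+z_j,\,z_1,\dots,z_l)
\]
of $Y^{l+1}$ are dual to matrices in $\GL_D(R)$, where $D=d(l+1)$. They define an action of the free group $F_l$, and its restriction to $Y\times\{(\alpha_1,\dots,\alpha_l)\}$ is the given action. Lift $\mu$ to $F_l$ by choosing a shortest word for each element of $\Gamma$ and then symmetrizing. The lift has finite first moment and projects to $\mu$.

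Put $m'=2m$ if $R_0=\Z$, and $m'=tm$ otherwise. Let $X$ be the dual of $R_0[1/m']^D$, and let $T$ be dual to multiplication by $m'$. The same matrices act on $X$ and commute with $T$, and restriction of characters maps $X$ equivariantly onto $Y^{l+1}$.

The map $T$ is expansive. If $R_0=\Z$, it is the natural extension of the expanding map $x\mapsto m'x$ of $\T^D$. If $R_0=\F_q[t]$, let $V$ be the finite group of vectors in $R_0^D$ whose entries have degree less than $\deg m'$. The groups $(m')^iV$ $(i\in\Z)$ generate $R_0[1/m']^D$, so $(X,T)$ is a subshift over the dual of $V$.

Now apply Corollary~\ref{cor:factors} to the preimage $Z\subseteq X$ of $Y\times\{(\alpha_1,\dots,\alpha_l)\}$.
\end{proof}

\section{Stationary measures generated by transient walks}\label{sec:examples}

The lamplighter walks of Kaimanovich and Vershik \cite{KV} can be realized by cellular automata, and they mark the limits of Theorem~\ref{theo:main}. Let $G=\Z^D$, and write the points of the full $G$-shift over the alphabet $\F_2^2$ as pairs $(a,m)$ of maps $G\to\F_2$. Consider the automorphisms
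\[
s_v(a,m)=(a(\,\cdot-v),m)\quad(v\in G),\qquad f(a,m)=(a+m,m).
\]
Let $v_1,v_2,\dots$ be independent with a common law $p$ on $G$, and put $S_n=v_1+\dots+v_n$. With fair bits $\epsilon_j,\epsilon_j'$, independent of each other and of the $v_j$, let $g_j=f^{\epsilon_j}s_{v_j}f^{\epsilon_j'}$. Denote the law of $g_j$ by $\mu_p$. It is symmetric if $p$ is, and $g_j$ and its inverse are block codes of radius at most $|v_j|$.

\begin{proposition}\label{prop:transient}
If the walk $(S_n)$ is transient, the action is not $\mu_p$-stiff.
\end{proposition}

\begin{proof}
Write $1_u$ for the indicator function of $u\in G$. Then $g_1\cdots g_n(0,1_0)=(a_n,1_0)$ with
\[
a_n=\sum_{j=1}^n\bigl(\epsilon_j1_{S_{j-1}}+\epsilon_j'1_{S_j}\bigr).
\]
By transience these points converge almost surely, and the law $\nu$ of their limit is stationary. For each $u\in G$,
\[
\nu\{a(u)=1\}=\tfrac12\,\PP(S_n=u\text{ for some }n\ge0).
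\]
Take $0\ne v\in\supp p$, so that $s_v\in\supp\mu_p$. If $s_v\nu=\nu$, the values at $u=v$ and $u=-v$ equal the value $\frac12$ at $u=0$. Then the walk visits both $v$ and $-v$ almost surely. By the strong Markov property it returns to $0$ almost surely, a contradiction.
\end{proof}

\begin{example}
\begin{enumerate}[a)]
\item Let $G=\Z$ and $p(1)=1$. Then $\mu_p$ has finite support, so symmetry cannot be dropped from Theorem~\ref{theo:main}.
\item Let $G=\Z$ and $0<\alpha<\beta<1$, and let $p(v)$ be proportional to $|v|^{-1-\beta}$ for $v\neq0$. This walk is transient \cite[\S8]{Spitzer}. So the first moment of the radius cannot be replaced by the moment of any order $\alpha<1$.
\item The simple random walk on $\Z^3$ shows that the theorem fails for $\Z^3$-subshifts, even for symmetric $\mu$ with finite support.
\end{enumerate}
\end{example}

\section{The remaining proofs}\label{sec:proofs}

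\subsection{Proof of Lemma~\ref{lem:transfer}}

Fix $n$ and $u$. Let $M\ge|u|$ be so large that $2\,\E(r(w_n)-u-2M)^+\le1$, and let $b>2M$. Let $x$ have law $\nu$, and put $A=[w_nx]_{b+u}$ and $B=[w_n'x]_{b-u}$. The interval $[-b,b]$ is the union of $[-b+2M,b-2M]$, of $J_+=[b-2M,b]$ and of $J_-=-J_+$. So \eqref{eq:basic} gives
\begin{equation}\label{eq:three-parts}
e_\nu(n,u,b)\le\kappa+\HH([x]_{b-2M}\mid A)+\HH([x]_{J_+}\mid A,B)+\HH([x]_{J_-}\mid A,B).
\end{equation}
By \eqref{eq:symmetric} and the choice of $M$, we have $\HH([x]_{b-2M}\mid A)\le2\kappa$.

To treat the right end, let $z=T^{b-M}x$. As $w_n$ and $w_n'$ commute with $T$,
\[
[z]_M=[x]_{J_+},\qquad[w_nz]_{M+u}=[w_nx]_{[b-2M-u,\,b+u]},\qquad[w_n'z]_{M-u}=[w_n'x]_{[b-2M+u,\,b-u]}.
\]
The last two intervals lie in the windows of $A$ and of $B$, respectively. By \eqref{eq:basic}, both $\HH([w_nz]_{M+u}\mid A)$ and $\HH([w_n'z]_{M-u}\mid B)$ are therefore at most $\kappa$, and so
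\[
\HH([x]_{J_+}\mid A,B)\le e_{T^{b-M}\nu}(n,u,M)+2\kappa .
\]
The same argument with $z=T^{M-b}x$ applies to $J_-$. Conditional entropy is a concave function of the underlying measure. Hence \eqref{eq:three-parts} yields
\begin{equation}\label{eq:localized}
e_\nu(n,u,b)\le7\kappa+2\,e_{\nu_{b-M}}(n,u,M).
\end{equation}

We claim that
\begin{equation}\label{eq:Jensen}
\Lim_be_{\nu_b}(n,u,M)\le e_{\bar\nu}(n,u,M).
\end{equation}
Write $\xi_j=\xi_{[-j,j]}$. For each probability $\tau$,
\[
e_\tau(n,u,M)=\sum_{g,g'}\mu^{*n}(g)\,\mu^{*n}(g')\,H_\tau\bigl(\xi_M\,\big|\,g^{-1}\xi_{M+u}\vee(g')^{-1}\xi_{M-u}\bigr).
\]
The entropies in this series are at most $\log\#\xi_M$. So the series converges uniformly in $\tau$, and it suffices to consider a single term with $g,g'\in\supp\mu^{*n}$. That term is a continuous concave function of the probability vector $(\tau(E))_E$, where $E$ runs through the cells of the common refinement of the three partitions. These cells have $\bar\nu$-null boundary, because the partitions $\xi_J$ are adapted to $\bar\nu$ and because $g$ and $g'$ preserve $\bar\nu$ by Corollary~\ref{cor:average}. Enclosing $1_E$ between continuous functions, we obtain $\Lim_b\nu_b(E)=\bar\nu(E)$. A continuous concave function on a simplex is the infimum of its affine majorants, so Jensen's inequality holds for $\Lim$. This proves \eqref{eq:Jensen}.

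By \eqref{eq:localized}, \eqref{eq:Jensen} and the translation invariance of $\Lim$, we have $e_\nu(n,u)\le7\kappa+2\,e_{\bar\nu}(n,u,M)$ for all large $M$. Applying $\Lim_M$ finishes the proof. \qed

\subsection{Proof of Lemma~\ref{lem:convexity}}

Put $A_b=[w_nx]_b$, $B_b=[w_n'x]_b$ and $C_b=[x]_b$. Then $\HH(A_b)=\HH(B_b)$ and $\HH(C_b)=H(C_b)$. By \eqref{eq:symmetric}, $|H(C_{b+1})-H(C_b)|\le3\kappa$. Hence
\[
\theta:=\Lim_b\bigl(H(C_{b+1})-H(C_b)\bigr)\le3\kappa .
\]
If $F$ is a sequence for which $F(b)-H(C_b)$ is bounded, translation invariance gives
\begin{equation}\label{eq:slope}
\Lim_b\bigl(F(b+s)-F(b)\bigr)=s\theta\qquad(s\in\N).
\end{equation}
By \eqref{eq:symmetric} and because $\E\,r(w_n)<\infty$, this applies to $F(b)=\HH(A_b)$ and to each of the sequences
\[
G_k(b):=\HH(A_{b+kt},B_{b-kt})\qquad(|k|\le K).
\]

Fix $b\ge Kt$ and write $C=C_b$. For $|k|\le K$ let $i=b+kt$ and $j=b-kt$. Then
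\begin{align*}
G_k(b+t)-G_k(b)&\le\HH(A_{i+t},B_{j+t}\mid A_i,B_j)\\
&\le\HH(C\mid A_i,B_j)+\HH(A_{i+t}\mid A_i,C)+\HH(B_{j+t}\mid B_j,C).
\end{align*}
The first term on the right equals $e_\nu(n,kt,b)$. Since $\HH(A_i\mid A_{i+t})\le\kappa$, the second one satisfies
\[
\HH(A_{i+t}\mid A_i,C)\le\HH(A_{i+t},C)-\HH(A_i,C)+\kappa,
\]
and the third one satisfies the analogous bound with $B$.

As $k$ runs from $-K$ to $K$, both $i$ and $j$ run through $b-Kt,\,b-(K-1)t,\dots,b+Kt$. So these bounds telescope. The pairs $(A_i,C)$ and $(B_i,C)$ have the same entropy, and with $b'=b+(K+1)t$ we get
\[
\sum_{|k|\le K}\bigl(G_k(b+t)-G_k(b)\bigr)\le\sum_{|k|\le K}e_\nu(n,kt,b)+2\bigl(\HH(A_{b'},C)-\HH(A_{b-Kt},C)\bigr)+(4K+2)\kappa .
\]
Here $\HH(A_{b-Kt},C)\ge H(C_b)$, and by \eqref{eq:symmetric}
\[
\HH(A_{b'},C)\le\HH(A_{b'})+\kappa\bigl(1+2\,\E(r(w_n)-Kt)^+\bigr).
\]
With $Q:=4\kappa\,\E(r(w_n)-Kt)^++4\kappa(K+1)$ it follows that
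\begin{align*}
2\bigl(H(C_b)-\HH(A_b)\bigr)\le{}&2\bigl(\HH(A_{b'})-\HH(A_b)\bigr)-\sum_{|k|\le K}\bigl(G_k(b+t)-G_k(b)\bigr)\\
&+\sum_{|k|\le K}e_\nu(n,kt,b)+Q .
\end{align*}
Apply $\Lim_b$. By \eqref{eq:slope}, the first line of the right-hand side contributes
\[
2(K+1)t\theta-(2K+1)t\theta=t\theta\le3\kappa t ,
\]
and the lemma follows. \qed

\end{document}
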